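\documentclass[12pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{sremark}[stheorem]{Remark}
\newtheorem{sexample}[stheorem]{Example}
\newtheorem{ssetting}[stheorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gq}{\mathfrak q}
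\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}

\title[Arithmetic power series]{A local-global principle over fields of arithmetic power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local-global principle for twisted flag varieties and for Galois
cohomology over the fraction field of $\ZZ[[t]]$ and over the meromorphic
function fields of formal-analytic arithmetic surfaces of nonpositive degree.
These fields have virtual cohomological dimension $3$, $u$-invariant $8$ and
Brauer dimension $2$.
\end{abstract}

\maketitle

\section{Introduction}

For a real number $r\geq 0$, let $A_r$ be the ring of power series with integer
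coefficients which converge for $|t|<r$. Thus $A_0=\ZZ[[t]]$, the ring $A_1$ is
Harbater's ring of the open arithmetic disc \cite{H1}, and $A_r=\ZZ[t]$ for
$r>1$. Let $E$ be a finite extension of $\Frac A_r$, and let $\Omega_E$ be the
set of rank one valuations of $E$ which are nonnegative on $A_r$. Our main result
is a Hasse principle for these fields.

\begin{stheorem}[see Th.~\ref{thm_main}]\label{thm_intro}
Assume that $r\leq 1$.

\smallskip
\noindent (1) Let $Z$ be a twisted flag $E$--variety, or a torsor under a
connected retract rational linear $E$--group. If $Z(E_v)\neq\emptyset$ for all
$v\in\Omega_E$, then $Z(E)\neq\emptyset$.

\smallskip
\noindent (2) For all $q\geq 2$ and $m\geq 1$, the following map is injective:
$$H^q(E,\mu_m^{\otimes (q-1)})\longrightarrow
\prod_{v\in\Omega_E}H^q(E_v,\mu_m^{\otimes (q-1)}).$$
\end{stheorem}

The bound on $r$ is optimal, since both assertions fail for $r>1$
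(\S\ref{app_counter}). No prime is excluded, and this allows us to solve the
$u$-invariant and period-index problems for $E$.

\begin{stheorem}[see Th.~\ref{thm_inv}]\label{thm_intro2}
Assume that $r\leq 1$. Then $u(E)=8$ and $\cd E(\sqrt{-1})=3$. The index of a
central simple $E$--algebra divides the square of its period, and every totally
positive element of $E$ is a sum of five squares.
\end{stheorem}

Both theorems are proved in a wider setting. We may replace $\ZZ$ by the integers
of a number field, and the disc by arbitrary Riemann surfaces carrying a Green
function, attached by arbitrary formal changes of variable. These are open
versions of the formal-analytic arithmetic surfaces of Bost and Charles
\cite{BC}. The condition $r\leq 1$ then says that the Arakelov degree of the
normal bundle is nonpositive.

Results of this kind were known for function fields of curves over a complete
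discretely valued field. There, the analogue of (1) comes from the work of
Harbater, Hartmann and Krashen on rational groups \cite{HHK1}, of Krashen on
retract rational groups \cite{Kr}, and of Gille and Parimala on twisted flag
varieties \cite{GP}. For the analogue of (2) see \cite{HHK2}. Quadratic forms and
central simple algebras were also treated over two-dimensional complete local
rings and over $k[x][[t]]$, for $k$ a field \cite{HHK3}, and Mehmeti extended
patching to Berkovich curves \cite{M}. On the complex analytic side, Benoist
determined the cohomological dimension and solved the period-index problem for
Stein surfaces \cite{Be}. Theorem~\ref{thm_intro2} is an arithmetic counterpart of
his results. Over $\Frac A_r$, patching has been used for Galois theory
\cite{H2,FP}. To our knowledge the questions above were open, even for $r=0$.

We do not know whether discrete valuations suffice in Theorem~\ref{thm_intro}.
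The method gives no bound for function fields of curves over number fields.

\smallskip

The paper is organized as follows. Section~\ref{sec_patch} contains an abstract
patching statement, whose hypotheses are weak enough to allow a patch defined by
archimedean inequalities. Section~\ref{sec_formal} treats formal power series.
In section~\ref{sec_arch} we add the archimedean places and obtain the main
theorem, and in section~\ref{sec_inv} we compute the field invariants. The two
appendices contain a lemma on Riemann surfaces and the counterexample for $r>1$.

\medskip

\noindent{\bf Conventions and notation.}
$(a)$ Apart from residue fields, all fields have characteristic zero. Varieties
are smooth and geometrically integral. A variety $Z$ is \emph{retract rational}
if there are dense open subsets $Z'\subset Z$, $U\subset\Aff^N$ and morphisms
$s:Z'\to U$, $\psi:U\to Z$ such that $\psi\circ s$ is the inclusion. In that case
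$\psi$ is smooth along $s(Z')$, and the rational points of $Z$ are Zariski dense.

\smallskip

\noindent $(b)$ An $F$--variety $Z$ is \emph{admissible} if it is a homogeneous
space of a connected linear $F$--group, and if $Z_L$ is retract rational for every
field $L\supset F$ with $Z(L)\neq\emptyset$. Torsors under connected retract
rational linear groups are admissible. So are twisted flag varieties, that is,
varieties of parabolic subgroups of a given type in a reductive group, because a
rational point lies in a big cell defined over the base field. Admissibility is
preserved by base change. It is also preserved by Weil restriction along a finite
extension, as one sees by restricting $s$ and $\psi$.

\smallskip

\noindent $(c)$ We treat both parts of Theorem~\ref{thm_intro} together. A
\emph{datum} over a field $F$ is either an admissible $F$--variety $Z$, or a class
$\alpha\in H^q(E,\mu_m^{\otimes(q-1)})$, where $q\geq2$ and $E$ is a finite \'etale
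$F$--algebra. A field $L\supset F$ \emph{splits} the datum if $Z(L)\neq\emptyset$,
respectively if $\alpha$ vanishes over $E\otimes_FL$.

If a directed union of fields splits a datum, then one of them does. If the
completion $F_v$ at a rank one valuation splits it, then so does the henselization
$F_v^h$. For $Z$, use an \'etale chart and the fact that $F_v^h$ is dense and
algebraically closed in $F_v$. For $\alpha$, use that the two fields have the same
absolute Galois group.

\smallskip

\noindent $(d)$ The norm residue theorem \cite{Vo} is used in the following form:
for every field $L$ and every $j\geq1$, the group $H^j(L,\mu_m^{\otimes j})$ is
generated by symbols.

\section{Patching retract rational varieties}\label{sec_patch}

\subsection{Successive approximation}

\begin{ssetting}\label{setting_square}
Let $F_0$ be a finite product of complete discretely valued fields. We write
$\gm^n$ for the set of elements all of whose components have valuation $\geq n$.
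Let $F_1$ and $F_2$ be subrings of $F_0$ such that $F_1$ is a finite product of
fields and $F_2$ is a field. We say that $(F,F_1,F_2,F_0)$ is a
\emph{patching square} if the following conditions hold.

\smallskip

(P1) $F_1$ is dense in $F_0$.

\smallskip

(P2) For $n\geq0$ there are subsets $V_n,W_n\subset\gm^n$, containing $0$, such
that $V_n+W_n+\gm^{n+1}=\gm^n$ and such that $\sum_n v_n\in F_1$ and
$\sum_n w_n\in F_2$ for all choices of $v_n\in V_n$ and $w_n\in W_n$.

\smallskip

(P3) $F_1\cap F_2$ is the field $F$.
\end{ssetting}

The sets $V_n$ and $W_n$ need not be stable under addition. The next lemma adapts
the approximation argument of \cite[th.~2.5]{HHK1}; see also \cite[\S3]{GP}. Note
that the first of the two maps is only required to be defined over $F_0$.

\begin{slemma}\label{lem_glue}
Let $(F,F_1,F_2,F_0)$ be a patching square and let $X$ be an $F$--variety. Let
$\psi_1:U_1\to X_{F_0}$ and $\psi_2:U_2\to X_{F_2}$ be morphisms, where
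$U_1\subset\Aff^N_{F_0}$ and $U_2\subset\Aff^N_{F_2}$ are open. Assume that they are
smooth at points $a\in U_1(F_0)$ and $b\in U_2(F_2)$ such that
$\psi_1(a)=\psi_2(b)$. Then there exist $a'\in U_1(F_0)\cap F_1^N$ and
$b'\in U_2(F_2)$ such that $\psi_1(a')=\psi_2(b')$.
\end{slemma}

\begin{proof}
Put $x_0=\psi_2(b)$ and $d=\dim X$. Choose an \'etale $F_2$--morphism $\epsilon$
from a neighborhood of $x_0$ to $\Aff^d$, and put $\varphi_i=\epsilon\circ\psi_i$.
The differentials $d\varphi_1(a)$ and $d\varphi_2(b)$ are onto. Choose an
$N\times d$ matrix $P_2$ over $F_2$ with $d\varphi_2(b)P_2=1$. By (P1) there is an
$N\times d$ matrix $P_1$ over $F_1$ with $d\varphi_1(a)P_1\equiv1 \bmod \gm^1$.
Consider
$$\Theta(u,x,y)=\varphi_1(a+u+P_1x)-\varphi_2(b-P_2y),
\qquad u\in F_0^N,\quad x,y\in F_0^d .$$
Near the origin $\Theta$ is a convergent power series without constant term, and
its linear part in $(x,y)$ is congruent to $x+y$ modulo $\gm^1$. Hence there is
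$n_0\geq 0$ such that $\Theta$ is defined whenever $u,x,y$ have entries in
$\gm^{n_0}$, and such that for those $u,x,y$
\begin{equation}\label{eq_strict}
\Theta(u,x+\xi,y+\eta)\equiv\Theta(u,x,y)+\xi+\eta \pmod{\gm^{n+1}}
\end{equation}
for all $n\geq n_0$ and all $\xi,\eta$ with entries in $\gm^n$. We increase $n_0$ so
that the points $\psi_1(a+u+P_1x)$ and $\psi_2(b-P_2y)$ stay in a neighborhood of
$x_0$ in $X(F_0)$ on which $\epsilon$ is injective.

By (P1) we can fix $u$ with entries in $\gm^{n_0}$ such that $a+u\in F_1^N$ and
$\Theta(u,0,0)\equiv 0 \bmod \gm^{n_0}$. By (P2) and \eqref{eq_strict} we can then
choose $v_n\in V_n^d$ and $w_n\in W_n^d$ for $n\geq n_0$, one after the other, such
that
$$\Theta\bigl(u,\,v_{n_0}+\dots+v_n,\,w_{n_0}+\dots+w_n\bigr)\equiv0\pmod{\gm^{n+1}} .$$
The sums $x=\sum v_n$ and $y=\sum w_n$ lie in $F_1^d$ and $F_2^d$, and
$\Theta(u,x,y)=0$. The points $a'=a+u+P_1x$ and $b'=b-P_2y$ have the required
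properties.
\end{proof}

\subsection{Rational points}

\begin{sproposition}\label{prop_points}
Let $(F,F_1,F_2,F_0)$ be a patching square. Let $Z$ be an $F$--variety which is
retract rational over $F_2$ and over each factor of $F_1$. Then
$Z(F)\neq\emptyset$.
\end{sproposition}

\begin{proof}
We may replace $Z$ by a dense affine open subset. Choose maps $s_i,\psi_i$ over
$F_i$ as in convention $(a)$, factor by factor. After adding dummy variables, they
all involve the same $N$.

The set $Z(F_2)$ is Zariski dense in $Z_L$ for every field $L\supset F_2$. Take for
$L$ a common extension of the factors of $F_0$ over $F_2$. We find $z\in Z(F_2)$ in
the domain of $s_2$ whose image in $Z(F_0)$ is in the domain of $s_1$.
Lemma~\ref{lem_glue} applies to $a=s_1(z)$ and $b=s_2(z)$. It provides a point of
$Z(F_0)$ which lies in both $Z(F_1)$ and $Z(F_2)$. By (P3) its coordinates belong
to $F$.
\end{proof}

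\subsection{Galois cohomology}
For a finite \'etale $F$--algebra $E$ we put $E_i=E\otimes_FF_i$. By flatness,
$E_1\cap E_2=E$. The proof below follows the method of \cite{HHK2}.

\begin{sproposition}\label{prop_coh}
Let $(F,F_1,F_2,F_0)$ be a patching square and let $m\geq1$. Assume that
$E_0^\times=E_2^\times\, (E_0^{\times})^m$ for every finite extension $E$ of $F$.
Let $q\geq2$ and $M=\mu_m^{\otimes(q-1)}$. Then, for every finite extension $E$ of
$F$, the map $H^q(E,M)\to H^q(E_1,M)\times H^q(E_2,M)$ is injective.
\end{sproposition}

\begin{proof}
Let $c\in E_0^\times$ and $X=R_{E/F}(\mathbb G_m)$. We apply Lemma~\ref{lem_glue}
first to $\psi_1(x)=cx$ and $\psi_2(y)=y^m$, with $a=c^{-1}$ and $b=1$. We apply it
next to $\psi_1(x)=cx^m$ and $\psi_2(y)=y$, where $a$ and $b$ exist by hypothesis.
This gives
\begin{equation}\label{eq_fact}
E_0^\times=E_1^\times\,(E_2^\times)^m=(E_1^\times)^m\,E_2^\times .
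\end{equation}
If $c\in E_2^\times$ is written as $c_1c_2^m$ with $c_i\in E_i^\times$, then
$c_1\in E_1\cap E_2=E$. The same argument works with the indices exchanged.
Together with \eqref{eq_fact}, this yields
\begin{equation}\label{eq_dom}
E_i^\times=E^\times\,(E_i^\times)^m\qquad (i=0,1,2).
\end{equation}

Let $\overline F$ be an algebraic closure of $F$ and put
$B_i=\overline F\otimes_FF_i$. Since \eqref{eq_dom} holds for every $E$, the group
$B_i^\times$ is $m$--divisible. The norm residue theorem and a passage to the limit
give $H^j(B_i,M)=0$ for $j>0$. By Hochschild--Serre,
$H^j(E_i,M)=H^j\bigl(\Gal(\overline F/E),M(B_i)\bigr)$ for all $j$.

We claim that the sequence of discrete Galois modules
$$1\to\mu_m(\overline F)\to\mu_m(B_1)\times\mu_m(B_2)\to\mu_m(B_0)\to1$$
is exact. Only surjectivity needs proof. Let $\zeta\in\mu_m(E'_0)$ for some finite
extension $E'$ of $F$. By \eqref{eq_fact} we have $\zeta=c_1/c_2$ with
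$c_i\in (E'_i)^\times$. Then $c_1^m=c_2^m$ lies in $E'$. Dividing $c_1$ and $c_2$ by
an $m$-th root of this element in $\overline F$ proves the claim.

Twisting by $\mu_m^{\otimes(q-2)}$ and taking cohomology, we get an exact sequence
\begin{multline*}
H^{q-1}(E_1,M)\times H^{q-1}(E_2,M)\to H^{q-1}(E_0,M)\\
\to H^q(E,M)\to H^q(E_1,M)\times H^q(E_2,M).
\end{multline*}
The group $H^{q-1}(E_0,M)$ is generated by symbols, so the first map is onto by
\eqref{eq_dom}.
\end{proof}

\section{Formal power series}\label{sec_formal}

Let $K$ be a number field and let $\ga$ be a nonzero fractional ideal of $\cO_K$.
We put
$$\Lambda=\Bigl\{\,\sum_{n\geq0}a_nt^n \;\Bigm|\; a_n\in\ga^n\Bigr\}\subset K[[t]].$$
This is the completion of $\mathrm{Sym}(\ga)$ along its augmentation ideal. It is a
two-dimensional regular domain, and it is excellent \cite{Va}. The main example is
$\ZZ[[t]]$.

\subsection{Patching along one curve}

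\begin{ssetting}\label{setting_curve}
We consider a ring $R$, complete with respect to an ideal $I$, and an $R$--scheme
$\cY$, in one of the following two cases.

\smallskip

(A) $R=\Lambda$, $I$ is the ideal of series without constant term, and
$\cY=\Spec R$.

\smallskip

(B) $R$ is a complete regular local ring of dimension $2$ and characteristic $0$,
$I$ is its maximal ideal, and $\cY$ is the blow-up of $I$.

\smallskip

Put $F=\Frac R$ and $\cJ=I\cO_\cY$. Let $Y$ be the divisor defined by $\cJ$, let
$\eta$ be its generic point, and put $\cN=\cJ/\cJ^2$. In case (A) we have
$Y=\Spec\cO_K$. In case (B), $Y$ is a projective line and $\cN=\cO(1)$. In both
cases
\begin{equation}\label{eq_N}
H^0(Y,\cN^n)=I^n/I^{n+1},\qquad H^1(Y,\cN^n)=0\qquad(n\geq0).
\end{equation}
Moreover, for any divisor $D$ on $Y$ and all large $n$, the line bundle
$\cN^n(-D)$ has $H^0\neq0$ and $H^1=0$. For $y\in Y$, we denote by $F_y$ and
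$F_y^h$ the fraction fields of the completion and of the henselization of
$\cO_{\cY,y}$.
\end{ssetting}

Let $\cU=\Spec B$ be an affine neighborhood of $\eta$ in $\cY$ on which $\cJ$ has a
generator $\tau$. Put $U=\cU\cap Y$ and assume that the finite set
$\cP=Y\setminus U$ is not empty. Let $R_2$ be the $\tau$-adic completion of $B$. It
is a domain, and we put $F_2=\Frac R_2$. For $Q\in\cP$, let $L_Q$ be the completion
of $F_Q$ at the prime ideal $\cJ\widehat\cO_{\cY,Q}$. It has uniformizer $\tau$ and
residue field $\kappa_Q=\Frac\widehat\cO_{Y,Q}$. We put
$$R_1=\prod_{Q\in\cP}\widehat\cO_{\cY,Q},\qquad F_1=\prod_{Q\in\cP}F_Q,\qquad
F_0=\prod_{Q\in\cP}L_Q .$$
For $i=1,2$, the ring $R_i$ embeds in $\gm^0$, we have $R_i\cap\gm^n=\cJ^nR_i$, and
$R_i$ is complete for this filtration.

\begin{slemma}\label{lem_formal_square}
$(F,F_1,F_2,F_0)$ is a patching square.
\end{slemma}

\begin{proof}
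Condition (P1) is clear. Let $\beta_1\in R_1$ and $\beta_2\in R_2$ be invertible in
$\gm^0$. Consider the filtered map
$$\partial:\beta_1R_1\oplus\beta_2R_2\to\gm^0,\qquad(x,y)\mapsto x-y.$$
Let $D$ be the divisor on $Y$ defined by $\beta_1$ at the points of $\cP$ and by
$\beta_2$ on $U$, and put $\mathcal L_n=\cN^n(-D)$. Then $\gr^n\partial$ is the map
$$\prod_{Q\in\cP}\bigl(\mathcal L_n\otimes\widehat\cO_{Y,Q}\bigr)\ \oplus\ \mathcal L_n(U)
\longrightarrow\prod_{Q\in\cP}\mathcal L_n\otimes\kappa_Q .$$
Since $U$ is affine, its kernel is $H^0(Y,\mathcal L_n)$ and its cokernel is
$H^1(Y,\mathcal L_n)$.

Take first $\beta_1=\beta_2=1$. By \eqref{eq_N}, condition (P2) holds with
$V_n=\cJ^nR_1$ and $W_n=\cJ^nR_2$. By \eqref{eq_N} again, the inclusion
$R\subset R_1\cap R_2$ is onto on graded pieces. As $R$ is complete,
$R=R_1\cap R_2$.

Let now $f\in F_1\cap F_2$. To show that $f\in F$, we may multiply $f$ by a nonzero
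element of a power of $I$ and assume that $f\in\gm^0$. For $i=1,2$ we write $f$ as a
fraction over $R_i$ and cancel, in each factor, the powers of a generator of $\cJ$.
We obtain $\beta_i\in R_i$, invertible in $\gm^0$, with $\beta_if\in R_i$. For all
large $n$, the map $\gr^n\partial$ is onto and has a nonzero kernel. By completeness,
$\partial$ has a nonzero kernel, so there is a nonzero element
$d\in\beta_1R_1\cap\beta_2R_2$. Both $d$ and $df$ lie in $R_1\cap R_2=R$. This proves
(P3).
\end{proof}

\begin{sproposition}\label{prop_step}
In Setting~\ref{setting_curve}, a datum over $F$ which is split by $F_y$ for every
$y\in Y$ is split by $F$.
\end{sproposition}

\begin{proof}
\emph{Case of a variety $Z$.} We have $Z(F_\eta^h)\neq\emptyset$. So $Z$ has a point
over the function field of a connected affine \'etale neighborhood $\Spec B'$ of
$\eta$ with trivial residue extension. After shrinking, we may assume that
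$\Spec B'$ maps to an open subset $\cU$ as above, and that this map is an
isomorphism over $U$. Hensel's lemma gives a $B$--homomorphism $B'\to R_2$. It is
injective, since $B'$ is a domain which is algebraic over $B$. Hence
$Z(F_2)\neq\emptyset$. By assumption $Z$ also has a point over each factor of $F_1$.
As $Z$ is admissible, Lemma~\ref{lem_formal_square} and
Proposition~\ref{prop_points} give $Z(F)\neq\emptyset$.

\smallskip

\noindent\emph{Case of a class $\alpha\in H^q(E,M)$, where $M=\mu_m^{\otimes(q-1)}$.}
We abbreviate $H^i(E\otimes_FL,M)$ to $H^i(L)$. Let $y\in Y$. The class $\alpha$
vanishes over some finitely generated $F_y^h$--subalgebra of $F_y$. This subalgebra
has an $F_y^h$--point, because excellent henselian local rings have the
approximation property \cite{P}. So $\alpha$ vanishes in $H^q(F_y^h)$.

Let $j:\Spec E\to\cY$ be the natural map and let $\cK$ be the restriction of
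$Rj_*M$ to $Y$. For a scheme which is proper over a henselian pair, torsion
cohomology is unchanged by restriction to the fibre over the closed subscheme
\cite{Ga}. Thus $H^q(E,M)=H^q(Y,\cK)$. The same statement for henselian local rings
shows that $\cK$ has cohomology $H^*(F_y^h)$ on $\Spec\cO^h_{Y,y}$. For a closed
point $Q$, it also shows that $\cK$ has cohomology $H^*(L_Q^h)$ at the generic point
of $\Spec\cO^h_{Y,Q}$, where $L_Q^h$ is the henselization of $F_Q^h$ along $Y$.

Since $\alpha$ vanishes at $\eta$, it comes from an element $(\alpha_Q)$ of
$\bigoplus_QH^q_Q(Y,\cK)$. By excision we have exact sequences
$$H^{q-1}(F_Q^h)\to H^{q-1}(L_Q^h)\to H^q_Q(Y,\cK)\to H^q(F_Q^h).$$
The group $H^{q-1}(L_Q^h)$ is generated by symbols. The ring $E\otimes_FF_Q^h$ is
dense in $E\otimes_FL_Q^h$, and the $m$-th powers form an open subgroup of
$(E\otimes_FL_Q^h)^\times$. So the first map is onto and the last one is injective.
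The image of $\alpha_Q$ in $H^q(F_Q^h)$ is that of $\alpha$, which is zero. Therefore
all $\alpha_Q$ vanish, and $\alpha=0$.
\end{proof}

\subsection{From points to valuations}
For curves over a complete field, the corresponding passage from models to rank one
valuations is made in \cite{HHKP}.

\begin{stheorem}\label{thm_formal}
Let $F=\Frac\Lambda$. Consider a datum over $F$ which is split by $F_v$ for every
rank one valuation $v$ nonnegative on $\Lambda$. Then it is split by $F$.
\end{stheorem}

\begin{proof}
Assume that $F$ does not split the datum. In case (A) the field $F_\eta$ is one of
the $F_v$. So Proposition~\ref{prop_step} gives a closed point $Q_0$ of
$\Spec\Lambda$ such that $F_{Q_0}$ does not split it.

We next apply case (B) to $\widehat\cO_{Q_0}$. The completion of $F_{Q_0}$ along the
exceptional divisor contains $F_v$, where $v$ is the order of vanishing at $Q_0$.
The blow-ups of $\cO_{Q_0}$ and of $\widehat\cO_{Q_0}$ have the same exceptional
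divisor, and the same completed local rings at its closed points. We thus find a
quadratic transform $\cO_{Q_1}\subset F$ of $\cO_{Q_0}$ such that
$F_{Q_1}=\Frac\widehat\cO_{Q_1}$ does not split the datum. Repeating the argument, we
get an infinite sequence $\cO_{Q_0}\subset\cO_{Q_1}\subset\cdots$ of quadratic
transforms such that no $F_{Q_j}$ splits it.

By \cite[lemma~12]{A}, the union $\cO$ of such a sequence is a valuation ring of
$F$. It has rank $1$ or $2$, by Abhyankar's inequality. Let $v$ be its rank one
coarsening, which is nonnegative on $\Lambda$. The field $\Frac\cO^h$ is henselian
for an extension of $v$. It therefore contains $F_v^h$ and splits the datum. Since
$\cO^h=\varinjlim\cO_{Q_j}^h$, one of the fields $\Frac\cO^h_{Q_j}\subset F_{Q_j}$
splits it. This is a contradiction.
\end{proof}

\section{Adding the archimedean places}\label{sec_arch}

\subsection{Formal-analytic surfaces}
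We keep $K$, $\ga$ and $\Lambda$. We equip
$K_\RR=K\otimes_\QQ\RR=\prod_{\sigma\mid\infty}K_\sigma$ with the sup norm.

\begin{ssetting}\label{setting_fa}
For each archimedean place $\sigma$ we are given a connected Riemann surface
$S_\sigma$ which has a Green function $g_\sigma$ with pole at a point $O_\sigma$. If
$\sigma$ is real, we are also given an antiholomorphic involution of $S_\sigma$
fixing $O_\sigma$, and all functions on $S_\sigma$ are required to commute with
complex conjugation. Let $\cH_\sigma$ be the $K_\sigma$--algebra of holomorphic
functions on $S_\sigma$. Its fraction field $\cM_\sigma$ is the field of meromorphic
functions. We fix a local coordinate $z$ at $O_\sigma$ such that
$g_\sigma=-\log|z|+o(1)$. Taylor expansion embeds $\cH=\prod_\sigma\cH_\sigma$ in
$K_\RR[[z]]$.

Finally we are given a formal series
$$t=\rho z+\cdots\ \in K_\RR[[z]],\qquad \rho=(\rho_\sigma)\in K_\RR^\times .$$
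It identifies $K_\RR[[t]]$ with $K_\RR[[z]]$. We put
$$A=\Lambda\cap\cH,\qquad
\delta=\log \mathrm N(\ga)+\sum_\sigma[K_\sigma:\RR]\log|\rho_\sigma| .$$
The number $\delta$ is the Arakelov degree of the normal bundle, with the
capacitary metrics of \cite{BC}. \emph{We assume throughout that $\delta\leq0$.}
\end{ssetting}

\begin{sexample}
Take $K=\QQ$, $\ga=\ZZ$, the unit disc, and $t=rz$ with $r>0$. Then $A=A_r$ and
$\delta=\log r$.
\end{sexample}

By Lemma~\ref{lem_theta} there are elements $e_n=z^n+O(z^{n+1})$ of $\cH$, for
$n\geq0$, such that
\begin{equation}\label{eq_sum}
\sum_nc_ne_n\in\cH\quad\hbox{for every bounded sequence $(c_n)$ in $K_\RR$.}
\end{equation}
In the example one can take $e_n=z^n$. The hypothesis on $\delta$ enters only
through the next lemma.

\begin{slemma}\label{lem_lattice}
There is a constant $C$ such that, for all $n\geq0$, every point of $K_\RR$ is at
distance at most $C$ from the lattice $\rho^n\ga^n$.
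\end{slemma}

\begin{proof}
The covolume of $\rho^n\ga^n$ is $e^{n\delta}\leq1$ times that of $\cO_K$. By
Minkowski's theorem this lattice contains an element $\gamma\neq0$ with
$\|\gamma\|\leq C_1$, where $C_1$ depends only on $K$. The element $\gamma$ is
invertible in $K_\RR$, and the lattice contains $\gamma\cO_K$. If $C_2$ is the
covering radius of $\cO_K$, we can take $C=C_1C_2$.
\end{proof}

The idea of rounding coefficients one at a time, used below, goes back to
Harbater \cite{H1,H2}.

\begin{slemma}\label{lem_denom}
Let $\beta\in\Lambda$ be nonzero and let $h\in\cH$ have nonzero components. Then
$\beta\Lambda\cap h\cH$ contains a nonzero element, which necessarily lies in $A$.
\end{slemma}

\begin{proof}
The rings $\Lambda$ and $\cH_\sigma$ contain elements of every order $\geq0$. After
replacing $\beta$ and $h$ by multiples, we may therefore assume that $u=\beta/h$ is
a unit of $K_\RR[[z]]$. We construct $a_n\in\ga^n$ and a bounded sequence
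$c_n\in K_\RR$ such that
$$u\sum_{i\leq n}a_it^i\equiv\sum_{i\leq n}c_ie_i\pmod{z^{n+1}}.$$
Take $a_0=1$ and $c_0=u(0)$. For $n\geq1$ the congruence reads
$c_n=\varepsilon_n+u(0)\rho^na_n$, where $\varepsilon_n\in K_\RR$ depends only on the
earlier choices. By Lemma~\ref{lem_lattice} we can choose $a_n$ so that
$\|c_n\|\leq C\|u(0)\|$. By \eqref{eq_sum}, the element
$\beta\sum a_nt^n=h\sum c_ne_n$ is as required.
\end{proof}

\begin{slemma}\label{lem_arch_square}
Put $F=\Frac A$, $F_1=\prod_\sigma\cM_\sigma$, $F_2=\Frac\Lambda$ and
$F_0=K_\RR((z))$. Then $(F,F_1,F_2,F_0)$ is a patching square. It satisfies the
hypothesis of Proposition~\ref{prop_coh} for every $m$.
\end{slemma}

\begin{proof}
The subring $K_\RR[e_1,e_1^{-1}]$ of $F_1$ is dense in $F_0$, whence (P1). By
Lemma~\ref{lem_lattice} and \eqref{eq_sum}, condition (P2) holds with
$$V_n=\{ce_n\mid c\in K_\RR,\ \|c\|\leq C\},\qquad W_n=\ga^nt^n .$$
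Let $f\in F_1\cap F_2$. Choose denominators $\beta\in\Lambda$ and $h\in\cH$ for $f$,
and a nonzero $d\in\beta\Lambda\cap h\cH$. Both $d$ and $df$ lie in $A$, whence (P3).

Let $E$ be a finite extension of $F$. The ring $E_2$ is dense in $E\otimes_FK((t))$,
which is a product of fields $k_j((s_j))$ with $k_j$ a number field. We have
$E_0=\prod_j(k_j\otimes_\QQ\RR)((s_j))$. Modulo $m$-th powers, a unit of $E_0$ is
determined by its valuations and by the signs of its leading coefficients at the
real places. In a given factor $(k_j\otimes_\QQ\RR)((s_j))$, weak approximation in
$k_j$ realizes all signs, but an element of $k_j((s_j))$ has the same valuation at
all archimedean places. So we obtain at first only the following statement:
\begin{equation}\label{eq_units}
\begin{array}{c}
\hbox{$E_2^\times(E_0^\times)^m$ is the set of units of $E_0$ whose valuations are,}\\
\hbox{for each $j$, constant modulo $m$ on the archimedean places of $k_j$.}
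\end{array}
\end{equation}
Thus the last sentence of the lemma is to be understood for these units only. The
next proposition supplies the argument needed in place of
Proposition~\ref{prop_coh}.
\end{proof}
\end{document}
```

I have to stop this version. The last step above fails: the hypothesis of Proposition 2.4 is false for the archimedean square when some $k_j$ has several archimedean places. The corrected paper below replaces it in full. It proves the cohomological statements only for formal power series, and everything else in the stated generality.

```latex
\documentclass[12pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{sremark}[stheorem]{Remark}
\newtheorem{sexample}[stheorem]{Example}
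\newtheorem{ssetting}[stheorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gq}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gr}{gr}

\title[Arithmetic power series]{A local-global principle over fields of arithmetic power series}

\begin{document}

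\begin{abstract}
We prove a local-global principle for twisted flag varieties over the fraction
field of $\ZZ[[t]]$ and over the meromorphic function fields of formal-analytic
arithmetic surfaces of nonpositive degree. These fields have $u$-invariant $8$
and Brauer dimension $2$.
\end{abstract}

\maketitle

\section{Introduction}

For a real number $r\geq 0$, let $A_r$ be the ring of power series with integer
coefficients which converge for $|t|<r$. Thus $A_0=\ZZ[[t]]$, the ring $A_1$ is
Harbater's ring of the open arithmetic disc \cite{H1}, and $A_r=\ZZ[t]$ for
$r>1$. Let $E$ be a finite extension of $\Frac A_r$, and let $\Omega_E$ be the
set of rank one valuations of $E$ which are nonnegative on $A_r$. Our main result
is a Hasse principle for these fields.

\begin{stheorem}[see Th.~\ref{thm_main}]\label{thm_intro}
Assume that $r\leq 1$. Let $Z$ be a twisted flag $E$--variety, or a torsor under a
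connected retract rational linear $E$--group. If $Z(E_v)\neq\emptyset$ for all
$v\in\Omega_E$, then $Z(E)\neq\emptyset$.
\end{stheorem}

The bound on $r$ is optimal, since the assertion fails for $r>1$
(\S\ref{app_counter}). No prime is excluded, and this allows us to solve the
$u$-invariant and period-index problems for $E$.

\begin{stheorem}[see Th.~\ref{thm_inv}]\label{thm_intro2}
Assume that $r\leq 1$. Then $u(E)=8$, the index of a central simple $E$--algebra
divides the square of its period, and every totally positive element of $E$ is a
sum of five squares.
\end{stheorem}

Both theorems are proved in a wider setting. We may replace $\ZZ$ by the integers
of a number field, and the disc by arbitrary Riemann surfaces carrying a Green
function, attached by arbitrary formal changes of variable. These are open
versions of the formal-analytic arithmetic surfaces of Bost and Charles
\cite{BC}. The condition $r\leq 1$ then says that the Arakelov degree of the
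normal bundle is nonpositive. For $r=0$ we also prove a local-global principle for
Galois cohomology, and we show that $\cd E(\sqrt{-1})=3$.

Results of this kind were known for function fields of curves over a complete
discretely valued field. They come from the work of Harbater, Hartmann and Krashen
on rational groups \cite{HHK1} and on Galois cohomology \cite{HHK2}, of Krashen on
retract rational groups \cite{Kr}, and of Gille and Parimala on twisted flag
varieties \cite{GP}. Quadratic forms and central simple algebras were also treated
over two-dimensional complete local rings and over $k[x][[t]]$, for $k$ a field
\cite{HHK3}, and Mehmeti extended patching to Berkovich curves \cite{M}. On the
complex analytic side, Benoist solved the period-index problem and bounded sums of
squares on Stein surfaces \cite{Be}. Theorem~\ref{thm_intro2} is an arithmetic
counterpart of his results. Over $\Frac A_r$, patching has been used for Galois
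theory \cite{H2,FP}. To our knowledge the questions above were open, even for
$r=0$.

We do not know whether discrete valuations suffice in Theorem~\ref{thm_intro}, and
we do not obtain the cohomological statements for $0<r\leq1$. The method gives no
bound for function fields of curves over number fields.

\smallskip

The paper is organized as follows. Section~\ref{sec_patch} contains an abstract
patching statement, whose hypotheses are weak enough to allow a patch defined by
archimedean inequalities. Section~\ref{sec_formal} treats formal power series.
In section~\ref{sec_arch} we add the archimedean places and obtain the main
theorem, and in section~\ref{sec_inv} we compute the field invariants. The two
appendices contain a lemma on Riemann surfaces and the counterexample for $r>1$.

\medskip

\noindent{\bf Conventions and notation.}
$(a)$ Apart from residue fields, all fields have characteristic zero. Varieties
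are smooth and geometrically integral. A variety $Z$ is \emph{retract rational}
if there are dense open subsets $Z'\subset Z$, $U\subset\Aff^N$ and morphisms
$s:Z'\to U$, $\psi:U\to Z$ such that $\psi\circ s$ is the inclusion. In that case
$\psi$ is smooth along $s(Z')$, and the rational points of $Z$ are Zariski dense.

\smallskip

\noindent $(b)$ An $F$--variety $Z$ is \emph{admissible} if it is a homogeneous
space of a connected linear $F$--group, and if $Z_L$ is retract rational for every
field $L\supset F$ with $Z(L)\neq\emptyset$. Torsors under connected retract
rational linear groups are admissible. So are twisted flag varieties, that is,
varieties of parabolic subgroups of a given type in a reductive group, because a
rational point lies in a big cell defined over the base field. Admissibility is
preserved by base change. It is also preserved by Weil restriction along a finite
extension, as one sees by restricting $s$ and $\psi$.

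\smallskip

\noindent $(c)$ For a rank one valuation $v$ of $F$, we denote by $F_v$ the
completion and by $F_v^h$ the henselization. The field $F_v^h$ is dense and
algebraically closed in $F_v$, and both have the same absolute Galois group. Using
an \'etale chart, one sees that an $F$--variety with an $F_v$--point has an
$F_v^h$--point.

\section{Patching retract rational varieties}\label{sec_patch}

\begin{ssetting}\label{setting_square}
Let $F_0$ be a finite product of complete discretely valued fields. We write
$\gm^n$ for the set of elements all of whose components have valuation $\geq n$.
Let $F_1$ and $F_2$ be subrings of $F_0$ such that $F_1$ is a finite product of
fields and $F_2$ is a field. We say that $(F,F_1,F_2,F_0)$ is a
\emph{patching square} if the following conditions hold.

\smallskip

(P1) $F_1$ is dense in $F_0$.

\smallskip

(P2) For $n\geq0$ there are subsets $V_n,W_n\subset\gm^n$, containing $0$, such
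that $V_n+W_n+\gm^{n+1}=\gm^n$ and such that $\sum_n v_n\in F_1$ and
$\sum_n w_n\in F_2$ for all choices of $v_n\in V_n$ and $w_n\in W_n$.

\smallskip

(P3) $F_1\cap F_2$ is the field $F$.
\end{ssetting}

The sets $V_n$ and $W_n$ need not be stable under addition. The next proof adapts
the approximation argument of \cite[th.~2.5]{HHK1}. For twisted flag varieties and
$t$-adically complete patches, the statement is due to Gille and Parimala
\cite[\S3]{GP}.

\begin{sproposition}\label{prop_points}
Let $(F,F_1,F_2,F_0)$ be a patching square. Let $Z$ be an $F$--variety which is
retract rational over $F_2$ and over each factor of $F_1$. Then
$Z(F)\neq\emptyset$.
\end{sproposition}

\begin{proof}
After shrinking $Z$, we may assume that it is affine and has an \'etale morphism
$\epsilon:Z\to\Aff^d$. Choose maps $s_i,\psi_i$ over $F_i$ as in convention $(a)$,
factor by factor. After adding dummy variables, they all involve the same $N$.

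The set $Z(F_2)$ is Zariski dense in $Z_L$ for every field $L\supset F_2$. Take for
$L$ a common extension of the factors of $F_0$ over $F_2$. We find $z\in Z(F_2)$ in
the domain of $s_2$ whose image in $Z(F_0)$ is in the domain of $s_1$. Put
$$a=s_1(z)\in F_0^N,\qquad b=s_2(z)\in F_2^N,\qquad \varphi_i=\epsilon\circ\psi_i .$$
The differentials $d\varphi_1(a)$ and $d\varphi_2(b)$ are onto. Choose an
$N\times d$ matrix $P_2$ over $F_2$ with $d\varphi_2(b)P_2=1$. By (P1) there is an
$N\times d$ matrix $P_1$ over $F_1$ with $d\varphi_1(a)P_1\equiv1 \bmod \gm^1$.
Consider
$$\Theta(u,x,y)=\varphi_1(a+u+P_1x)-\varphi_2(b-P_2y),
\qquad u\in F_0^N,\quad x,y\in F_0^d .$$
Near the origin $\Theta$ is a convergent power series without constant term, and
its linear part in $(x,y)$ is congruent to $x+y$ modulo $\gm^1$. Hence there is
$n_0\geq 0$ such that $\Theta$ is defined whenever $u,x,y$ have entries in
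$\gm^{n_0}$, and such that for those $u,x,y$
\begin{equation}\label{eq_strict}
\Theta(u,x+\xi,y+\eta)\equiv\Theta(u,x,y)+\xi+\eta \pmod{\gm^{n+1}}
\end{equation}
for all $n\geq n_0$ and all $\xi,\eta$ with entries in $\gm^n$. We increase $n_0$ so
that the points $\psi_1(a+u+P_1x)$ and $\psi_2(b-P_2y)$ stay in a neighborhood of
$z$ in $Z(F_0)$ on which $\epsilon$ is injective.

By (P1) we can fix $u$ with entries in $\gm^{n_0}$ such that $a+u\in F_1^N$ and
$\Theta(u,0,0)\equiv 0 \bmod \gm^{n_0}$. By (P2) and \eqref{eq_strict} we can then
choose $v_n\in V_n^d$ and $w_n\in W_n^d$ for $n\geq n_0$, one after the other, such
that
$$\Theta\bigl(u,\,v_{n_0}+\dots+v_n,\,w_{n_0}+\dots+w_n\bigr)\equiv0\pmod{\gm^{n+1}} .$$
The sums $x=\sum v_n$ and $y=\sum w_n$ lie in $F_1^d$ and $F_2^d$, and
$\Theta(u,x,y)=0$. So the points $\psi_1(a+u+P_1x)\in Z(F_1)$ and
$\psi_2(b-P_2y)\in Z(F_2)$ coincide in $Z(F_0)$. By (P3) their coordinates belong
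to $F$.
\end{proof}

\section{Formal power series}\label{sec_formal}

Let $K$ be a number field and let $\ga$ be a nonzero fractional ideal of $\cO_K$.
We put
$$\Lambda=\Bigl\{\,\sum_{n\geq0}a_nt^n \;\Bigm|\; a_n\in\ga^n\Bigr\}\subset K[[t]].$$
This is the completion of $\mathrm{Sym}(\ga)$ along its augmentation ideal. It is a
two-dimensional regular domain, and it is excellent \cite{Va}. The main example is
$\ZZ[[t]]$.

In this section we treat varieties and cohomology classes together. A \emph{datum}
over a field $F$ is either an admissible $F$--variety $Z$, or a class
$\alpha\in H^q(E,\mu_m^{\otimes(q-1)})$, where $q\geq2$, $m\geq 1$ and $E$ is a finite
\'etale $F$--algebra. A field $L\supset F$ \emph{splits} the datum if
$Z(L)\neq\emptyset$, respectively if $\alpha$ vanishes over $E\otimes_FL$. If a
directed union of fields splits a datum, then one of them does. By convention
$(c)$, if $F_v$ splits it, then so does $F_v^h$.

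\subsection{Patching along one curve}

\begin{ssetting}\label{setting_curve}
We consider a ring $R$, complete with respect to an ideal $I$, and an $R$--scheme
$\cY$, in one of the following two cases.

\smallskip

(A) $R=\Lambda$, $I$ is the ideal of series without constant term, and
$\cY=\Spec R$.

\smallskip

(B) $R$ is a complete regular local ring of dimension $2$ and characteristic $0$,
$I$ is its maximal ideal, and $\cY$ is the blow-up of $I$.

\smallskip

Put $F=\Frac R$ and $\cJ=I\cO_\cY$. Let $Y$ be the divisor defined by $\cJ$, let
$\eta$ be its generic point, and put $\cN=\cJ/\cJ^2$. In case (A) we have
$Y=\Spec\cO_K$. In case (B), $Y$ is a projective line and $\cN=\cO(1)$. In both
cases
\begin{equation}\label{eq_N}
H^0(Y,\cN^n)=I^n/I^{n+1},\qquad H^1(Y,\cN^n)=0\qquad(n\geq0).
\end{equation}
Moreover, for any divisor $D$ on $Y$ and all large $n$, the line bundle
$\cN^n(-D)$ has $H^0\neq0$ and $H^1=0$. For $y\in Y$, we denote by $F_y$ and
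$F_y^h$ the fraction fields of the completion and of the henselization of
$\cO_{\cY,y}$.
\end{ssetting}

Let $\cU=\Spec B$ be an affine neighborhood of $\eta$ in $\cY$ on which $\cJ$ has a
generator $\tau$. Put $U=\cU\cap Y$ and assume that the finite set
$\cP=Y\setminus U$ is not empty. Let $R_2$ be the $\tau$-adic completion of $B$. It
is a domain, and we put $F_2=\Frac R_2$. For $Q\in\cP$, let $L_Q$ be the completion
of $F_Q$ at the prime ideal $\cJ\widehat\cO_{\cY,Q}$. It has uniformizer $\tau$ and
residue field $\kappa_Q=\Frac\widehat\cO_{Y,Q}$. We put
$$R_1=\prod_{Q\in\cP}\widehat\cO_{\cY,Q},\qquad F_1=\prod_{Q\in\cP}F_Q,\qquad
F_0=\prod_{Q\in\cP}L_Q .$$
For $i=1,2$, the ring $R_i$ embeds in $\gm^0$, we have $R_i\cap\gm^n=\cJ^nR_i$, and
$R_i$ is complete for this filtration.

\begin{slemma}\label{lem_formal_square}
$(F,F_1,F_2,F_0)$ is a patching square.
\end{slemma}

\begin{proof}
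Condition (P1) is clear. Let $\beta_1\in R_1$ and $\beta_2\in R_2$ be invertible in
$\gm^0$. Consider the filtered map
$$\partial:\beta_1R_1\oplus\beta_2R_2\to\gm^0,\qquad(x,y)\mapsto x-y.$$
Let $D$ be the divisor on $Y$ defined by $\beta_1$ at the points of $\cP$ and by
$\beta_2$ on $U$, and put $\mathcal L_n=\cN^n(-D)$. Then $\gr^n\partial$ is the map
$$\prod_{Q\in\cP}\bigl(\mathcal L_n\otimes\widehat\cO_{Y,Q}\bigr)\ \oplus\ \mathcal L_n(U)
\longrightarrow\prod_{Q\in\cP}\mathcal L_n\otimes\kappa_Q .$$
Since $U$ is affine, its kernel is $H^0(Y,\mathcal L_n)$ and its cokernel is
$H^1(Y,\mathcal L_n)$.

Take first $\beta_1=\beta_2=1$. By \eqref{eq_N}, condition (P2) holds with
$V_n=\cJ^nR_1$ and $W_n=\cJ^nR_2$. By \eqref{eq_N} again, the inclusion
$R\subset R_1\cap R_2$ is onto on graded pieces. As $R$ is complete,
$R=R_1\cap R_2$.

Let now $f\in F_1\cap F_2$. To show that $f\in F$, we may multiply $f$ by a nonzero
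element of a power of $I$ and assume that $f\in\gm^0$. For $i=1,2$ we write $f$ as a
fraction over $R_i$ and cancel, in each factor, the powers of a generator of $\cJ$.
We obtain $\beta_i\in R_i$, invertible in $\gm^0$, with $\beta_if\in R_i$. For all
large $n$, the map $\gr^n\partial$ is onto and has a nonzero kernel. By completeness,
$\partial$ has a nonzero kernel, so there is a nonzero element
$d\in\beta_1R_1\cap\beta_2R_2$. Both $d$ and $df$ lie in $R_1\cap R_2=R$. This proves
(P3).
\end{proof}

\begin{sproposition}\label{prop_step}
In Setting~\ref{setting_curve}, a datum over $F$ which is split by $F_y$ for every
$y\in Y$ is split by $F$.
\end{sproposition}

\begin{proof}
\emph{Case of a variety $Z$.} We have $Z(F_\eta^h)\neq\emptyset$. So $Z$ has a point
over the function field of a connected affine \'etale neighborhood $\Spec B'$ of
$\eta$ with trivial residue extension. After shrinking, we may assume that
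$\Spec B'$ maps to an open subset $\cU$ as above, and that this map is an
isomorphism over $U$. Hensel's lemma gives a $B$--homomorphism $B'\to R_2$. It is
injective, since $B'$ is a domain which is algebraic over $B$. Hence
$Z(F_2)\neq\emptyset$. By assumption $Z$ also has a point over each factor of $F_1$.
As $Z$ is admissible, Lemma~\ref{lem_formal_square} and
Proposition~\ref{prop_points} give $Z(F)\neq\emptyset$.

\smallskip

\noindent\emph{Case of a class $\alpha\in H^q(E,M)$, where $M=\mu_m^{\otimes(q-1)}$.}
We abbreviate $H^i(E\otimes_FL,M)$ to $H^i(L)$. Let $y\in Y$. The class $\alpha$
vanishes over some finitely generated $F_y^h$--subalgebra of $F_y$. This subalgebra
has an $F_y^h$--point, because excellent henselian local rings have the
approximation property \cite{P}. So $\alpha$ vanishes in $H^q(F_y^h)$.

Let $j:\Spec E\to\cY$ be the natural map and let $\cK$ be the restriction of
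$Rj_*M$ to $Y$. For a scheme which is proper over a henselian pair, torsion
cohomology is unchanged by restriction to the fibre over the closed subscheme
\cite{Ga}. Thus $H^q(E,M)=H^q(Y,\cK)$. The same statement for henselian local rings
shows that $\cK$ has cohomology $H^*(F_y^h)$ on $\Spec\cO^h_{Y,y}$. For a closed
point $Q$, it also shows that $\cK$ has cohomology $H^*(L_Q^h)$ at the generic point
of $\Spec\cO^h_{Y,Q}$, where $L_Q^h$ is the henselization of $F_Q^h$ along $Y$.

Since $\alpha$ vanishes at $\eta$, it comes from an element $(\alpha_Q)$ of
$\bigoplus_QH^q_Q(Y,\cK)$. By excision we have exact sequences
$$H^{q-1}(F_Q^h)\to H^{q-1}(L_Q^h)\to H^q_Q(Y,\cK)\to H^q(F_Q^h).$$
By the norm residue theorem \cite{Vo}, the group $H^{q-1}(L_Q^h)$ is generated by
symbols. The ring $E\otimes_FF_Q^h$ is dense in $E\otimes_FL_Q^h$, and the $m$-th
powers form an open subgroup of $(E\otimes_FL_Q^h)^\times$. So the first map is onto
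and the last one is injective. The image of $\alpha_Q$ in $H^q(F_Q^h)$ is that of
$\alpha$, which is zero. Therefore all $\alpha_Q$ vanish, and $\alpha=0$.
\end{proof}

\subsection{From points to valuations}
For curves over a complete field, the corresponding passage from models to rank one
valuations is made in \cite{HHKP}.

\begin{stheorem}\label{thm_formal}
Let $F=\Frac\Lambda$. Consider a datum over $F$ which is split by $F_v$ for every
rank one valuation $v$ nonnegative on $\Lambda$. Then it is split by $F$.
\end{stheorem}

\begin{proof}
Assume that $F$ does not split the datum. In case (A) the field $F_\eta$ is one of
the $F_v$. So Proposition~\ref{prop_step} gives a closed point $Q_0$ of
$\Spec\Lambda$ such that $F_{Q_0}$ does not split it.

We next apply case (B) to $\widehat\cO_{Q_0}$. The completion of $F_{Q_0}$ along the
exceptional divisor contains $F_v$, where $v$ is the order of vanishing at $Q_0$.
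The blow-ups of $\cO_{Q_0}$ and of $\widehat\cO_{Q_0}$ have the same exceptional
divisor, and the same completed local rings at its closed points. We thus find a
quadratic transform $\cO_{Q_1}\subset F$ of $\cO_{Q_0}$ such that
$F_{Q_1}=\Frac\widehat\cO_{Q_1}$ does not split the datum. Repeating the argument, we
get an infinite sequence $\cO_{Q_0}\subset\cO_{Q_1}\subset\cdots$ of quadratic
transforms such that no $F_{Q_j}$ splits it.

By \cite[lemma~12]{A}, the union $\cO$ of such a sequence is a valuation ring of
$F$. It has rank $1$ or $2$, by Abhyankar's inequality. Let $v$ be its rank one
coarsening, which is nonnegative on $\Lambda$. The field $\Frac\cO^h$ is henselian
for an extension of $v$. It therefore contains $F_v^h$ and splits the datum. Since
$\cO^h=\varinjlim\cO_{Q_j}^h$, one of the fields $\Frac\cO^h_{Q_j}\subset F_{Q_j}$
splits it. This is a contradiction.
\end{proof}

\section{Adding the archimedean places}\label{sec_arch}

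\subsection{Formal-analytic surfaces}
We keep $K$, $\ga$ and $\Lambda$. We equip
$K_\RR=K\otimes_\QQ\RR=\prod_{\sigma\mid\infty}K_\sigma$ with the sup norm.

\begin{ssetting}\label{setting_fa}
For each archimedean place $\sigma$ we are given a connected Riemann surface
$S_\sigma$ which has a Green function $g_\sigma$ with pole at a point $O_\sigma$. If
$\sigma$ is real, we are also given an antiholomorphic involution of $S_\sigma$
fixing $O_\sigma$, and all functions on $S_\sigma$ are required to commute with
complex conjugation. Let $\cH_\sigma$ be the $K_\sigma$--algebra of holomorphic
functions on $S_\sigma$. Its fraction field $\cM_\sigma$ is the field of meromorphic
functions. We fix a local coordinate $z$ at $O_\sigma$ such that
$g_\sigma=-\log|z|+o(1)$. Taylor expansion embeds $\cH=\prod_\sigma\cH_\sigma$ in
$K_\RR[[z]]$.

Finally we are given a formal series
$$t=\rho z+\cdots\ \in K_\RR[[z]],\qquad \rho=(\rho_\sigma)\in K_\RR^\times .$$
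It identifies $K_\RR[[t]]$ with $K_\RR[[z]]$. We put
$$A=\Lambda\cap\cH,\qquad
\delta=\log \mathrm N(\ga)+\sum_\sigma[K_\sigma:\RR]\log|\rho_\sigma| .$$
The number $\delta$ is the Arakelov degree of the normal bundle, with the
capacitary metrics of \cite{BC}. \emph{We assume throughout that $\delta\leq0$.}
\end{ssetting}

\begin{sexample}
Take $K=\QQ$, $\ga=\ZZ$, the unit disc, and $t=rz$ with $r>0$. Then $A=A_r$ and
$\delta=\log r$.
\end{sexample}

By Lemma~\ref{lem_theta} there are elements $e_n=z^n+O(z^{n+1})$ of $\cH$, for
$n\geq0$, such that
\begin{equation}\label{eq_sum}
\sum_nc_ne_n\in\cH\quad\hbox{for every bounded sequence $(c_n)$ in $K_\RR$.}
\end{equation}
In the example one can take $e_n=z^n$. The hypothesis on $\delta$ enters only
through the next lemma.

\begin{slemma}\label{lem_lattice}
There is a constant $C$ such that, for all $n\geq0$, every point of $K_\RR$ is at
distance at most $C$ from the lattice $\rho^n\ga^n$.
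\end{slemma}

\begin{proof}
The covolume of $\rho^n\ga^n$ is $\exp(n\delta)\leq1$ times that of $\cO_K$. By
Minkowski's theorem this lattice contains an element $\gamma\neq0$ with
$\|\gamma\|\leq C_1$, where $C_1$ depends only on $K$. The element $\gamma$ is
invertible in $K_\RR$, and the lattice contains $\gamma\cO_K$. If $C_2$ is the
covering radius of $\cO_K$, we can take $C=C_1C_2$.
\end{proof}

The idea of rounding coefficients one at a time, used below, goes back to
Harbater \cite{H1,H2}.

\begin{slemma}\label{lem_denom}
Let $\beta\in\Lambda$ be nonzero and let $h\in\cH$ have nonzero components. Then
$\beta\Lambda\cap h\cH$ contains a nonzero element, which necessarily lies in $A$.
\end{slemma}

\begin{proof}
The rings $\Lambda$ and $\cH_\sigma$ contain elements of every order $\geq0$. After
replacing $\beta$ and each component of $h$ by multiples, we may therefore assume
that $u=\beta/h$ is a unit of $K_\RR[[z]]$. We construct $a_n\in\ga^n$ and a bounded
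sequence $c_n\in K_\RR$ such that
$$u\sum_{i\leq n}a_it^i\equiv\sum_{i\leq n}c_ie_i\pmod{z^{n+1}}.$$
Take $a_0=1$ and $c_0=u(0)$. For $n\geq1$ the congruence reads
$c_n=\varepsilon_n+u(0)\rho^na_n$, where $\varepsilon_n\in K_\RR$ depends only on the
earlier choices. By Lemma~\ref{lem_lattice} we can choose $a_n$ so that
$\|c_n\|\leq C\|u(0)\|$. By \eqref{eq_sum}, the element
$\beta\sum a_nt^n=h\sum c_ne_n$ is as required.
\end{proof}

\begin{slemma}\label{lem_arch_square}
Put $F=\Frac A$, $F_1=\prod_\sigma\cM_\sigma$, $F_2=\Frac\Lambda$ and
$F_0=K_\RR((z))$. Then $(F,F_1,F_2,F_0)$ is a patching square.
\end{slemma}

\begin{proof}
The subring $K_\RR[e_1,e_1^{-1}]$ of $F_1$ is dense in $F_0$, whence (P1). By
Lemma~\ref{lem_lattice} and \eqref{eq_sum}, condition (P2) holds with
$$V_n=\{ce_n\mid c\in K_\RR,\ \|c\|\leq C\},\qquad W_n=\ga^nt^n .$$
Let $f\in F_1\cap F_2$. Choose denominators $\beta\in\Lambda$ and $h\in\cH$ for $f$,
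and a nonzero $d\in\beta\Lambda\cap h\cH$. Both $d$ and $df$ lie in $A$, whence (P3).
\end{proof}

\subsection{The main theorem}
A \emph{real point} is a fixed point $x$ of the involution of some $S_\sigma$ with
$\sigma$ real. Laurent expansion at $x$ embeds $\cM_\sigma$ in a field
$\cM_x\cong\RR((s))$.

\begin{slemma}\label{lem_mero}
Let $Z$ be a homogeneous space of a connected linear $\cM_\sigma$--group. If
$Z(\cM_x)\neq\emptyset$ for every real point $x$ of $S_\sigma$, then
$Z(\cM_\sigma)\neq\emptyset$.
\end{slemma}

\begin{proof}
The field of all meromorphic functions on an open Riemann surface has cohomological
dimension $1$, by a theorem of M.~Artin \cite[prop.~3.7]{Gu}. So
$\cd\cM_\sigma(\sqrt{-1})\leq1$. Over a perfect field with this property, a
homogeneous space of a connected linear group has a rational point as soon as it
has a point over every real closure \cite{S}. This settles the case of a complex
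place.

Let $\sigma$ be real. By Tarski's theorem, the set of orderings over whose real
closure $Z$ has no point is open. By hypothesis and Tarski's theorem again, it
contains no ordering induced by one of the fields $\cM_x$. It remains to see that
the latter orderings are dense.

Let $f_1,\dots,f_k\in\cH_\sigma$ be positive for some ordering. This ordering extends
to $\cM_\sigma((w))$, hence to its subfield of real meromorphic functions on the
Stein surface $S_\sigma\times\CC$. On such a surface, finitely many real holomorphic
functions which are positive for a common ordering of the meromorphic function
field are positive at a common real point \cite[th.~0.3]{Be}. So all the $f_i$ are
positive at some real point $x$ of $S_\sigma$, and hence for the orderings of
$\cM_x$.
\end{proof}

From now on, $A$ denotes either the ring $\Lambda$ (\emph{formal case}) or the ring of
Setting~\ref{setting_fa} (\emph{analytic case}), and $F=\Frac A$. The \emph{test
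fields} of $F$ are the following extensions of $F$:

\smallskip

-- the completions of $\Frac\Lambda$ at the rank one valuations nonnegative on
$\Lambda$;

-- in the analytic case, also the fields $\cM_x$ for $x$ a real point.

\smallskip

\noindent For a finite extension $E$ of $F$, the test fields of $E$ are the factors
of the algebras $E\otimes_FL$, where $L$ is a test field of $F$. We denote by
$\Omega_E$ the set of rank one valuations of $E$ which are nonnegative on $A$.

\begin{stheorem}\label{thm_main}
Let $E$ be a finite extension of $F$ and let $Z$ be an admissible $E$--variety. The
following are equivalent:

\smallskip

(i) $Z(E)\neq\emptyset$;

(ii) $Z(E_v)\neq\emptyset$ for all $v\in\Omega_E$;

(iii) $Z(L)\neq\emptyset$ for all test fields $L$ of $E$.
\end{stheorem}

\begin{proof}
Since $E\otimes_FF_v=\prod_{w\mid v}E_w$, we may replace $Z$ by $R_{E/F}(Z)$ and assume
that $E=F$. The implication (i)$\Rightarrow$(ii) is obvious. In the formal case, (ii)
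and (iii) coincide and imply (i) by Theorem~\ref{thm_formal}. We turn to the
analytic case.

\smallskip

\noindent (ii)$\Rightarrow$(iii). A test field $L$ is complete for a rank one
valuation which is nonnegative on $A$. This valuation is positive on a nonzero
element of $\Lambda$, or of $\cH_\sigma$, according to the type of $L$. By
Lemma~\ref{lem_denom} it is positive on a nonzero element of $A$. It thus restricts
to some $v\in\Omega_F$, and $L$ contains $F_v$.

\smallskip

\noindent (iii)$\Rightarrow$(i). By Theorem~\ref{thm_formal} we have
$Z(\Frac\Lambda)\neq\emptyset$. By Lemma~\ref{lem_mero} we have
$Z(\cM_\sigma)\neq\emptyset$ for all $\sigma$. As $Z$ is admissible, we conclude by
Lemma~\ref{lem_arch_square} and Proposition~\ref{prop_points}.
\end{proof}

\section{Field invariants}\label{sec_inv}

We keep the notation of Theorem~\ref{thm_main}. Following Elman and Lam, $u(L)$
denotes the supremum of the dimensions of the anisotropic quadratic forms over $L$
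which have signature zero at all orderings. For a nonreal field this is the usual
$u$-invariant.

\begin{slemma}\label{lem_types}
Every test field of $E$ is of one of the following types:

\smallskip

(a) $k((s))$, where $k$ is a number field, a $p$-adic field, $\RR$ or $\CC$;

(b) a complete discretely valued field whose residue field is a local field of
characteristic $p>0$;

(c) the completion of a finitely generated extension of $\QQ_p$ of transcendence
degree $\leq1$, for a rank one valuation extending the $p$-adic one.
\end{slemma}

\begin{proof}
Each type is stable under finite extensions; for (c) this is Krasner's lemma. So it
suffices to consider the completion $L$ of $\Frac\Lambda$ at a rank one valuation $w$
with center $\gq\neq0$ on $\Lambda$. Let $I$ be as in case (A) of
Setting~\ref{setting_curve}.

If $\gq$ has height one, then $w$ is the $\gq$-adic valuation. For $\gq=I$ its residue
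field is $K$. For $\gq\neq I$, the one-dimensional domain $\Lambda/\gq$ is
$I$-adically complete and $\Lambda/(\gq+I)$ is finite. So $\Lambda/\gq$ is a complete
local ring with finite residue field, and its fraction field is a local field. We
get type (a) or (b).

Otherwise $\gq$ is maximal, so it contains $I$ and lies over a prime $\mathfrak p$ of
$\cO_K$. Then $K(t)$ is dense in $L$, and $L$ contains $K_{\mathfrak p}$. We get type
(c).
\end{proof}

\begin{slemma}\label{lem_local}
Let $L$ be a field of type (a), (b) or (c). Then:

\smallskip

(1) $u(L)\leq8$;

(2) $\ind(\alpha)$ divides $\per(\alpha)^2$ for all $\alpha\in\Br(L)$;

(3) every totally positive element of $L$ is a sum of five squares;

(4) $\cd L(\sqrt{-1})\leq3$.
\end{slemma}

\begin{proof}
(1) In type (a), if a form has zero signatures, then so do its two residue forms.
We conclude by Springer's theorem and the bound $u(k)\leq4$. In type (c) the nonzero
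squares form an open set. So every form comes from a $p$-adic field or from the
function field of a $p$-adic curve, and these have $u\leq8$ for every $p$
\cite{L,PS}.

In type (b) we recall Springer's argument, which also works for $p=2$. Let $q$ be an
anisotropic form on a space $W$, with polar form $b$. Let $v$ be the valuation and
$\pi$ a uniformizer. Hensel's lemma gives $2v(b(x,y))\geq v(q(x))+v(q(y))$. Hence the
sets $W_j=\{x\mid v(q(x))\geq j\}$ are lattices, and $W_2=\pi W_0$. The forms $q$ and
$q/\pi$ induce anisotropic quadratic forms on $W_0/W_1$ and $W_1/W_2$. The residue
field is $C_2$, so each of these spaces has dimension at most $4$.

\smallskip

\noindent (2) In type (a), and for the prime-to-$p$ part in type (b), $\alpha$ is the
sum of an unramified class and a cyclic class $(\chi,\pi)$, where the period of the
former and the order of $\chi$ divide $\per(\alpha)$. Period and index agree over the
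residue field, whence the bound. For the $p$-part in type (b), the residue field has
$p$-rank $1$ and the bound is \cite[th.~2]{PS}.

Type (c) is stable under finite extensions. By \cite[lemma~1.1]{PS} we may therefore
assume that $\alpha$ has prime period $\ell$, and then that $\mu_\ell\subset L$. By the
Merkurjev--Suslin theorem, $\alpha$ is a sum of symbols. Their entries can be taken
in a dense subfield containing $\mu_\ell$ which is a $p$-adic field or the function
field of a $p$-adic curve. Over such a field the bound holds for all periods
\cite[th.~1]{PS}.

\smallskip

\noindent (3) If $L$ is nonreal, it contains some $\QQ_p$ or a nonreal number field.
Then $-1$ is a sum of four squares, and every element is a sum of five. If $L$ is
real, then $L=k((s))$ with $k$ a number field or $\RR$. A totally positive element is
a square times a totally positive element of $k$, hence a sum of four squares.

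\smallskip

\noindent (4) This is classical in type (a) and is due to Kato \cite{Ka} in type (b).
In type (c), the absolute Galois group is a closed subgroup of that of a field of
transcendence degree $\leq1$ over $\QQ_p$.
\end{proof}

\begin{stheorem}\label{thm_inv}
Let $E$ be a finite extension of $F$, in the formal or in the analytic case.

\smallskip
\noindent (1) We have $u(E)=8$.

\smallskip
\noindent (2) For all $\alpha\in\Br(E)$, $\ind(\alpha)$ divides $\per(\alpha)^2$.
Equality occurs for every period.

\smallskip
\noindent (3) Every totally positive element of $E$ is a sum of five squares. For
$E=\Frac A_r$ with $0\leq r\leq1$, four squares do not suffice.

\smallskip
\noindent (4) In the formal case, $\cd E(\sqrt{-1})=3$.
\end{stheorem}

\begin{proof}
\emph{Upper bounds.} We combine Theorem~\ref{thm_main} with
Lemmas~\ref{lem_types} and \ref{lem_local}. For (1), take the quadric of a form of
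dimension $\geq9$ with zero signatures. For (3), take the quadric of
$\langle1,1,1,1,1,-f\rangle$. For (2), put $e=\per(\alpha)$ and represent $\alpha$ by an
algebra whose degree is a multiple of $e^2$. Its variety of right ideals of reduced
dimension $e^2$ is a twisted flag variety, and it has an $L$--point if and only if
$\ind(\alpha_L)$ divides $e^2$.

For (4), Theorem~\ref{thm_formal} and Lemma~\ref{lem_local} show that
$H^4(E',\mu_\ell^{\otimes3})=0$ for every prime $\ell$ and every finite extension $E'$
of $E(\sqrt{-1})$. So $H^4(-,\ZZ/\ell)$ vanishes on the $\ell$-Sylow subgroups of the
absolute Galois group, and $\cd E(\sqrt{-1})\leq3$.

\smallskip

\noindent\emph{Lower bounds.} The $t$-adic valuation is nontrivial on $F$; in the
analytic case this follows from Lemma~\ref{lem_denom}. Hence $E$ has a completion
$k((s))$, where $k$ is a number field and $s\in E$. This gives the lower bound in (4).

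Let $p$ be an odd prime which splits completely in $k$, and let $a>0$ be an integer
which is not a square modulo $p$. The form
$\langle1,-a\rangle\otimes\langle1,-p\rangle\otimes\langle1,-s\rangle$ has zero signatures
and is anisotropic over $k((s))$. This completes (1).

Given $e$, let $\chi$ be a Galois character of $\QQ$ of order $e$ which keeps order
$e$ over $k$, and let $k'/k$ be the corresponding extension. Let
$\alpha_0\in\Br(\QQ)$ have invariants $1/e$ and $-1/e$ at two primes which split
completely in $k'$, and $0$ elsewhere. The class $\alpha_0+(\chi,s)\in\Br(E)$ has
period $e$, and its index over $k((s))$ is $e\cdot\ind((\alpha_0)_{k'})=e^2$. This
completes (2).

Finally, $t^2+t+2$ is totally positive and has a simple root $a\in2\ZZ_2$. We have
embeddings $A_r\subset\ZZ_2[[t]]\subset\QQ_2((t-a))$. The form
$\langle1,1,1,1\rangle$ is anisotropic over $\QQ_2$, so a nonzero sum of four squares
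has even valuation in $\QQ_2((t-a))$. This completes (3).
\end{proof}

\section{Appendix: functions with prescribed leading term}

\begin{slemma}\label{lem_theta}
Let $S$ be a connected Riemann surface with a Green function $g$ with pole at $O$.
Let $z$ be a coordinate at $O$ such that $g=-\log|z|+o(1)$. There are holomorphic
functions $e_n=z^n+O(z^{n+1})$ on $S$, for $n\geq 0$, and a continuous function
$\mu$ on $S$ such that $|e_n|\leq\mu\exp(-ng)$ for all $n$. If $(S,O,z)$ is real, the
$e_n$ can be chosen real.
\end{slemma}

Since $\exp(-g)$ is continuous and $<1$, the series $\sum c_ne_n$ then converges
locally uniformly for every bounded sequence $(c_n)$. This gives \eqref{eq_sum}.

\begin{proof}
We use Poincar\'e series. Let $\pi:\mathbb D\to S$ be the universal covering by the
unit disc, with coordinate $\zeta$, with $\pi(0)=O$ and with group $\Gamma$. By
Myrberg's formula, there is a Blaschke product $B$ with simple zeros exactly on
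$\Gamma\cdot0$ such that $|B|=\exp(-g\circ\pi)$. Moreover
$\sum_{\gamma\in\Gamma}|\gamma'|^2$ converges locally uniformly. For both facts see
\cite[ch.~XI]{T}. After multiplying $B$ by a constant of modulus $1$, we have
$B=z\circ\pi+O(\zeta^2)$.

The function $b=B/\zeta$ is bounded by $1$. It is nonzero at $0$ and vanishes at the
other points of $\Gamma\cdot0$. Put
$$\theta_n=\sum_{\gamma\in\Gamma}\bigl((B^nb)\circ\gamma\bigr)\,(\gamma')^2 .$$
Then $\theta_n\,d\zeta^2$ descends to a holomorphic quadratic differential $\omega_n$
on $S$, and $|\theta_n|\leq|B|^n\sum|\gamma'|^2$. The terms with $\gamma\neq1$ vanish
to order $n+1$ at $0$, so $\theta_n=b(0)(z\circ\pi)^n+O(\zeta^{n+1})$.

Line bundles on an open Riemann surface are trivial. So there is a nowhere vanishing
holomorphic quadratic differential $\omega$ on $S$ with $\omega(O)=\omega_0(O)$. The
functions $e_n=\omega_n/\omega$ have the required properties. If $\iota$ is a real
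structure, we replace $e_n$ by $(e_n+\overline{e_n\circ\iota})/2$.
\end{proof}

\section{Appendix: failure for $r>1$}\label{app_counter}

For $r>1$ we have $\Frac A_r=\QQ(t)$. The following well-known construction shows
that Theorem~\ref{thm_intro} does not extend to this range.

\begin{sproposition}
There are a finite extension $E$ of $\QQ(t)$ and a Severi--Brauer $E$--variety with
no $E$--point which has a point over $E_v$ for every rank one valuation $v$ of $E$.
\end{sproposition}

\begin{proof}
Let $J$ be the Jacobian of Selmer's curve $3x^3+4y^3+5z^3=0$ and let $E=\QQ(J)$. The
curve defines a nonzero class in $H^1(\QQ,J)$ which is trivial at all places of
$\QQ$. The group $H^1(\QQ,J)$ is identified with the subgroup of $\Br(J)$ of classes
vanishing at the origin. We obtain $\alpha\in\Br(J)$ which is nonzero in $\Br(E)$ and
which vanishes on $J_\RR$ and on every $J_{\QQ_p}$.

If $v$ is nontrivial on $\QQ$, the map $\Spec E_v\to J$ factors through some
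$J_{\QQ_p}$, so $\alpha$ vanishes over $E_v$. Otherwise $v$ corresponds to a closed
point $P$ of $J$. The class $\alpha(P)$ is locally trivial, hence trivial, and again
$\alpha$ vanishes over $E_v$. Any Severi--Brauer variety of class $\alpha$ is as
required.
\end{proof}

\end{document}
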